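# Sharp stability for Barthe's inequality, and dimension-free stability for the Brascamp–Lieb inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Barthe's reverse Brascamp–Lieb inequality is stable, with the optimal exponent, for every datum that has a Gaussian extremizer. When all extremizers are Gaussian, the deficit controls the squared Hellinger distance to them. The constant is then a universal multiple of an explicit spectral gap, and this dependence is optimal. For the same data we prove dimension-free stability of the direct inequality, and hence of the sharp Young inequality.

## 1. Introduction

### Setting

Lehec [L1, Theorems 2 and 3] gave a stochastic proof of the sharp Brascamp–Lieb and Barthe inequalities for data $(c_i,B_i)_{i\le m}$ that admit a matrix $A>0$ with
$$A^{-1}=\sum_i c_iB_i^*(B_iAB_i^*)^{-1}B_i .$$
These are the data with a Gaussian extremizer. Replacing $B_i$ by $(B_iAB_i^*)^{-1/2}B_iA^{1/2}$ is a change of variables that preserves all deficits and distances below. We may therefore assume that the datum is *geometric*: it consists of nonzero subspaces $E_i\subset\mathbb R^n$, with orthogonal projections $P_i$, and weights $c_i\in(0,1]$ such that
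$$\sum_i c_iP_i=I .$$

All functions are nonnegative and Borel. A tuple $(f_1,\dots,f_m;h)$ is *admissible* if each $f_i$ is a probability density on $E_i$ and
$$h\Big(\sum_i c_ix_i\Big)\ge\prod_i f_i(x_i)^{c_i}\qquad\text{for all }x_i\in E_i .$$
The inequalities of Barthe [B] and of Brascamp–Lieb [BL, Li] state, respectively, that
$$\delta:=\log\int h\ge0,\qquad \delta_{\rm BL}:=1-\int\prod_i f_i(P_ix)^{c_i}\,dx\ge0 .$$

For $S\subset\{1,\dots,m\}$ put $c_S=\sum_{i\in S}c_i$ and
$$F_S=\bigcap_{i\in S}E_i\cap\bigcap_{i\notin S}E_i^\perp .$$
The nonzero $F_S$ are the *independent subspaces*. They are mutually orthogonal, and each has $c_S=1$. Let $F_*$ be the orthogonal complement of their sum.

A *model* is a product probability density $g=g_*\otimes\bigotimes_S g_S$ on $\mathbb R^n=F_*\oplus\bigoplus_SF_S$ such that:

- $g_*$ is Gaussian, with covariance commuting with every $P_i|_{F_*}$;
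- $g_S$ is log-concave whenever $|S|\ge2$.

Let $g_i$ be the marginal of $g$ on $E_i$. One checks factor by factor that $g=\prod_i(g_i\circ P_i)^{c_i}$ and that $(g_1,\dots,g_m;g)$ is admissible, with $\delta=0$.

We write $d_H(f,g)=\|\sqrt f-\sqrt g\|_2$ for the Hellinger distance.

### Previous results

For the **direct** inequality, the extremizers were described in [BCCT, V]. Quantitative stability for restricted exponents is due to Christ for Young's inequality and to Bennett and Christ for general data (see [BC]). Ammari [A] proved that $\delta_{\rm BL}$ controls the squared Hellinger distance to the extremizers for every extremizable datum, with a constant depending on the datum. Ammari and Figalli [AF] treated data without extremizers.

For the **reverse** inequality, Böröczky, Kalantzopoulos and Xi [BKX] showed that the equality cases are the translated marginals of models. Sharp stability in the Prékopa–Leindler case, where every $E_i=\mathbb R^n$, is due to Figalli, van Hintum and Tiba [FHT]. Another proof is in [MR]. To my knowledge no stability theorem was known for general geometric data, and [A] mentions the reverse inequality as a further goal.

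### New results

**Theorem 1.** For every geometric datum there is a constant $C$ such that every admissible tuple with $\delta\le1$ satisfies
$$\inf_{g,\,a_i}\Big\{\sum_i\|f_i-g_i(\cdot-a_i)\|_1+\Big\|h-g\Big(\cdot-\sum_ic_ia_i\Big)\Big\|_1\Big\}\le C\sqrt\delta .$$
The infimum is over models $g$ and vectors $a_i\in E_i$.

Let $\mathcal C$ be the algebra of matrices that commute with all $P_i$, and let $\mathcal C_+$ be the set of its positive definite elements. Put $\Lambda_k=\sum_ic_iP_i^{\otimes k}$. On matrices, $\Lambda_2A=\sum_ic_iP_iAP_i$. Define
$$\kappa=1-\max\big\{\|\Lambda_2|_{\mathcal C^\perp}\|,\ \|\Lambda_3\|\big\}.$$
We show in Section 2 that $\kappa>0$ exactly when there is no independent subspace. We also show that $\kappa$ is unchanged when each $P_i$ is replaced by $P_i\otimes I_d$.

**Theorem 2.** There is a universal constant $c>0$ such that, for every geometric datum and every admissible tuple,
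$$\delta\ge c\,\kappa\,\min\Big\{1,\ \inf_{\Gamma\in\mathcal C_+,\ a_i\in E_i}\ \sum_ic_i\,d_H^2\big(f_i,N(a_i,\Gamma|_{E_i})\big)\Big\}.$$

**Theorem 3.** If $\kappa>0$, there is $c>0$, depending only on $\kappa$ and $c_1,\dots,c_m$, such that all probability densities $f_i$ satisfy
$$\delta_{\rm BL}\ge c\inf_{\Gamma\in\mathcal C_+,\ b\in\mathbb R^n}\ \sum_ic_i\,d_H^2\big(f_i,N(P_ib,\Gamma|_{E_i})\big).$$

Compared with [A], the new point in Theorem 3 is that $c$ does not depend on the dimensions.

For example, Young's inequality on $\mathbb R$, with $c_i\in(0,1)$ and $c_1+c_2+c_3=2$, satisfies Lehec's condition [L1]. Its geometric form consists of three distinct lines in the plane, so $\kappa>0$. Tensoring with $I_d$ gives, for probability densities on $\mathbb R^d$,
$$\iint f_1(x+y)^{c_1}f_2(y)^{c_2}f_3(x)^{c_3}\,dx\,dy\le \mathbf A^d\Big(1-c\inf_g\sum_id_H^2(f_i,g_i)\Big).$$
Here $\mathbf A^d$ is the sharp constant, $g$ runs over the normalized Gaussian maximizers, and **$c$ is independent of $d$**.

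The proof of Theorem 2 also gives an estimate that is uniform over all rank-one data.

**Theorem 4.** Let $v_i$ be unit vectors with $\sum_i c_iv_i\otimes v_i=I$, and let $f$ be a probability density on $\mathbb R$. If $h(\sum_i c_it_iv_i)\ge\prod_i f(t_i)^{c_i}$ for all real $t_i$, then, with $c>0$ universal,
$$\log\int h\ge c\,\Theta\inf_{g\text{ Gaussian}}d_H^2(f,g),\qquad \Theta=\sum_{i,j}c_ic_j\langle v_i,v_j\rangle^2\big(1-|\langle v_i,v_j\rangle|\big).$$

Section 6 shows that the exponents in Theorems 1–3 and the factor $\kappa$ in Theorem 2 are optimal. It also shows that $d_H$ cannot replace $L^1$ in Theorem 1. Data without Gaussian extremizers are not treated here.

### Two quoted theorems

Let $D$ denote relative entropy and $\mathcal I$ relative Fisher information. Write $\gamma_t=N(0,tI)$ and $\gamma=\gamma_1$. Recall that $d_H^2\le D$ and $d_H^2\le\|\cdot\|_1\le2d_H$. Besides classical facts we use two stability theorems.

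**(LS)** [DEFFL] There is a universal $\beta>0$ such that, in every dimension, every probability density $f$ with $\mathcal I(f|\gamma)<\infty$ satisfies
$$\tfrac12\mathcal I(f|\gamma)-D(f\|\gamma)\ge\beta\inf_ad_H^2(f,N(a,I)).$$
The distance in [DEFFL] is $\inf_{\lambda,b}\|\sqrt{f/\gamma}-\lambda e^{b\cdot x}\|^2_{L^2(\gamma)}$. Optimizing in $\lambda$ shows that it is at least half of the infimum above.

**(PL)** [FHT, Corollary 1.6] Let $p_1,p_2$ be probability densities on $\mathbb R^d$ and let $0<\lambda<1$. Suppose that $k(\lambda x+(1-\lambda)y)\ge p_1(x)^\lambda p_2(y)^{1-\lambda}$ for all $x,y$, and that $\int k=1+\eta$. Then $p_1$ and a translate of $p_2$ are within $C_{d,\lambda}\sqrt\eta$ in $L^1$ of one log-concave function.

We use (PL) only for Theorem 1.

## 2. Preliminaries

Matrices and tensors carry the Hilbert–Schmidt norm $|\cdot|$, and $G$ denotes a standard Gaussian vector.

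### Symmetries and truncation

For $\Gamma\in\mathcal C_+$,
$$\sum_ic_i\log\det(\Gamma|_{E_i})=\sum_ic_i\operatorname{tr}(P_i\log\Gamma)=\log\det\Gamma .\tag{1}$$
Hence pushing all functions forward by $\Gamma$ preserves admissibility and both deficits. Translating each $f_i$ by $a_i$, and $h$ by $\sum c_ia_i$, preserves admissibility and $\delta$. Translating each $f_i$ by $P_ib$ preserves $\delta_{\rm BL}$.

To estimate the $f_i$ in Theorems 1, 2 and 4, we may assume that $\delta<\infty$ and that **each $f_i$ is bounded with compact support**. Indeed, replace $f_i$ by the normalization of $\min(f_i,R)1_{|x|\le R}$, multiply $h$ by the corresponding constant, and let $R\to\infty$.

### The spectral gap

We have $0\preceq\Lambda_{k+1}\preceq\Lambda_k\otimes I\preceq I$. Also
$$\langle A,(I-\Lambda_2)A\rangle=\sum_ic_i|P_iA(I-P_i)|^2=\sum_ic_i|(I-P_i)AP_i|^2,$$
so the fixed space of $\Lambda_2$ is $\mathcal C$. Thus $\kappa$ depends only on the spectra of $\Lambda_2$ and $\Lambda_3$, which are unchanged by tensoring with $I_d$.

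The orthogonal projection onto $\mathcal C$ is $\Pi=\lim_k\Lambda_2^k$. It therefore preserves symmetry, positivity and trace. It also commutes with left and right multiplication by elements of $\mathcal C$.

If $0\ne v\in F_S$, then $\Lambda_3$ fixes $v^{\otimes3}$, so $\kappa=0$. Conversely, suppose $\kappa=0$, so that $\Lambda_3\tau=\tau$ for some $\tau\neq0$. Let $P_i^{(a)}$ act on the $a$-th factor. Since
$$\sum_i c_i|P_i^{(a)}\tau|^2=|\tau|^2=\sum_i c_i|P_i^{\otimes3}\tau|^2,$$
we have $P_i^{(a)}\tau=P_i^{\otimes 3}\tau$ for $a=1,2,3$. Consequently
$$P_i^{(1)}P_j^{(1)}\tau=P_j^{(2)}P_i^{(3)}\tau=P_j^{(1)}P_i^{(1)}\tau .$$
View $\tau$ as a linear map from the last two factors to the first. Its range is invariant under the $P_i$, and they commute on it. They therefore have a common eigenvector, which lies in some $F_S$.

Let $k\ge1$, let $\mathcal H$ be a Hilbert space, and let $v_i\in E_i^{\otimes k}\otimes\mathcal H$. Put $v=\sum c_iv_i$. By Cauchy–Schwarz,
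$$|v|^2=\sum_ic_i\langle v_i,P_i^{\otimes k}v\rangle\le\Big(\sum_ic_i|v_i|^2\Big)^{1/2}\langle\Lambda_kv,v\rangle^{1/2}.\tag{2}$$
So $|v|^2\le\sum c_i|v_i|^2$ always, and
$$|v|^2\le(1-\kappa)\sum_ic_i|v_i|^2\quad\text{if }k\ge3,\text{ or if }k=2,\ \mathcal H=\mathbb R,\ v\perp\mathcal C.\tag{3}$$

We apply this to chaos expansions. Let $B$ be a standard Brownian motion in $\mathbb R^n$. If a square-integrable $E_i^{\otimes r}$-valued random variable is a function of $P_iB$, its $k$-th Wiener chaos kernel lies in $E_i^{\otimes(k+r)}\otimes\mathcal H$, where $\mathcal H$ is $L^2$ of the time simplex. The same holds for Hermite expansions of functions of $P_iG$, with $\mathcal H=\mathbb R$.

## 3. Proof of Theorems 2 and 4

We keep the remainder in Lehec's argument and expand it in Wiener chaos. The Föllmer process was used earlier for other stability problems in [ELS, EM].

Let $X$ have a bounded, compactly supported density $f$. Put $X_t=X+B_t$ with $B$ independent of $X$, and $f_t=f*\gamma_t$. The matrix
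$$H_t:=\nabla^2\log f_t(X_t)=t^{-2}\operatorname{Cov}(X|X_t)-t^{-1}I$$
is bounded for $t$ bounded away from $0$.

The reversed process $Z_s=X_{T-s}$ solves
$$dZ_s=u_s\,ds+dW_s,\qquad u_s=\nabla\log f_{T-s}(Z_s),\tag{4}$$
for a Brownian motion $W$. For any solution of (4), Itô's formula and the heat equation give
$$du_s=\nabla^2\log f_{T-s}(Z_s)\,dW_s .\tag{5}$$
In particular, the Fisher information matrix $J(t)=-\mathbb EH_t$ satisfies $J'=-\mathbb EH_t^2$.

### 3.1. A criterion for closeness to a Gaussian

**Lemma 5.** Put $\rho(t)=\mathbb E|H_t+(1+t)^{-1}I|^2$ and $R(f)=\int_0^\infty t\rho(t)\,dt$. Then
$$\inf_ad_H^2(f,N(a,I))\le CR(f),$$
with $C$ universal.

*Proof.* Write $R=R(f)$ and $b_t=X_t+(1+t)\nabla\log f_t(X_t)$. By (4) and (5), $b_t$ is a martingale in reversed time, and
$$\mathbb E|b_t-b_{t'}|^2=\int_t^{t'}(1+r)^2\rho(r)\,dr\qquad(0<t<t').\tag{6}$$

*The estimate at time 1.* Let
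$$L(t)=\frac{1+t}2\,\mathcal I(f_t|\gamma_{1+t})-D(f_t\|\gamma_{1+t})=\frac{\mathbb E|b_t|^2}{2(1+t)}-D(f_t\|\gamma_{1+t}).$$
De Bruijn's identity $D'=-\mathcal I/2$ and (6) give $L'=-(1+t)\rho/2$. By the logarithmic Sobolev inequality, $0\le L(t)\le\mathbb E|b_1|^2/(2+2t)$ for $t\ge1$. Hence
$$L(1)=\frac12\int_1^\infty(1+t)\rho(t)\,dt\le R.$$
For a vector $a$ put $\eta_a=d_H(f_1,N(a,2I))$. After rescaling, (LS) gives $\inf_a\eta_a^2\le R/\beta$.

*From time 1 to time 0.* With $t=2-s$, the process $Z_s=X_t$ has drift $(b_t-Z_s)/(1+t)$. Let $\tilde Z$ have the same initial value $X_2$ and drift $(b_2-\tilde Z_s)/(1+t)$, where $b_2=b_2(X_2)$. By Girsanov's theorem and (6), the laws of the paths satisfy
$$D(Z\|\tilde Z)\le\frac12\int_0^2\frac{\mathbb E|b_t-b_2|^2}{(1+t)^2}\,dt=\frac12\int_0^2r(1+r)\rho(r)\,dr\le\frac32R .$$

For $t\in\{0,1\}$ define
$$K_t(y,b)=N\Big(\frac{(2-t)b+(1+t)y}3,\ \frac23I\Big).$$
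The law of $\tilde Z_{2-t}$ given $\tilde Z_0=y$ is $K_t(y,b_2(y))$. Consider four laws on pairs of points:

- $\mathsf P_t$, the law of $(X_2,X_t)$;
- $\tilde{\mathsf P}_t=f_2(y)\,dy\,K_t(y,b_2(y))$;
- $\mathsf Q_t=f_2(y)\,dy\,K_t(y,a)$;
- $\mathsf G_t=N(a,3I)(dy)\,K_t(y,a)$, which is the law of $(X_2,X_t)$ when $X\sim N(a,I)$.

Put $r_0=\sqrt{3R/2}$. Markov kernels contract $d_H$, so
$$d_H(\mathsf P_t,\tilde{\mathsf P}_t)\le r_0,\qquad d_H(\mathsf Q_t,\mathsf G_t)\le\eta_a,\qquad d_H(\mathsf P_1,\mathsf G_1)\le\eta_a .$$
Thus $d_H(\tilde{\mathsf P}_1,\mathsf Q_1)\le r_0+2\eta_a$. Moreover,
$$d_H^2(K_t(y,b),K_t(y,a))=2-2e^{-(2-t)^2|b-a|^2/48}.$$
Since $1-e^{-4x}\le4(1-e^{-x})$, it follows that $d_H(\tilde{\mathsf P}_0,\mathsf Q_0)\le2d_H(\tilde{\mathsf P}_1,\mathsf Q_1)$. Therefore
$$d_H(f,N(a,I))\le d_H(\mathsf P_0,\mathsf G_0)\le3r_0+5\eta_a .$$
Take the infimum over $a$. ∎

### 3.2. Finding the covariance

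Define $X_i$, $f_{i,t}$, $H_{i,t}$ and $J_i(t)$ from $f_i$ as above, extending matrices by zero on $E_i^\perp$. Put
$$M(t)=\Pi\sum_ic_iJ_i(t),\qquad e(t)=\sum_ic_i\mathbb E|H_{i,t}|^2-|M(t)|^2,\qquad\Delta=\int_0^\infty te(t)\,dt .$$
Expanding the square gives
$$\sum_ic_i\mathbb E|H_{i,t}+AP_i|^2=e(t)+|A-M(t)|^2\qquad(A\in\mathcal C).\tag{7}$$
Taking $A=M(t)$ shows that $e\ge0$.

**Lemma 6.** After pushing the $f_i$ forward by a suitable element of $\mathcal C_+$,
$$\min\Big\{1,\sum_ic_i\inf_{a_i}d_H^2(f_i,N(a_i,I))\Big\}\le C\Delta,$$
with $C$ universal.

*Proof.* Let $\operatorname{Ent}$ denote differential entropy. On $\mathcal C_+$ consider
$$\Psi(\Gamma)=\sum_ic_i\operatorname{Ent}(X_i+\Gamma^{1/2}P_iG)-\tfrac14\log\det\Gamma .$$
Each $f_i$ is at most a multiple of $\gamma$. So the density of $X_i+\Gamma^{1/2}P_iG$ is at most a multiple of $\det((I+\Gamma)|_{E_i})^{-1/2}$. By (1),
$$\Psi(\Gamma)\ge\tfrac12\log\det(\Gamma^{1/2}+\Gamma^{-1/2})-\text{const}.$$
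Hence $\Psi$ has a minimizer $\Gamma_0$. After pushing forward by $\Gamma_0^{-1/2}$, the minimizer is $I$.

By de Bruijn's identity, the derivative of $\Psi$ at $I$ in a symmetric direction $A\in\mathcal C$ is $\frac12\operatorname{tr}(M(1)A)-\frac14\operatorname{tr}A$. Thus $M(1)=I/2$.

Put $V=\Pi\sum_ic_i\mathbb E(H_{i,t}+MP_i)^2$. Then $V\succeq0$ and $\operatorname{tr}V=e$. The properties of $\Pi$ and the identity $J_i'=-\mathbb EH_{i,t}^2$ give
$$M'=-M^2-V.$$
So $K=M-(1+t)^{-1}I$ satisfies
$$\big((1+t)^2K\big)'=-(1+t)^2(K^2+V),\qquad K(1)=0 .$$

Let $I_t$ be the interval with endpoints $1$ and $t$. We have $|K^2+V|\le\operatorname{tr}(K^2+V)=|K|^2+e$. Also $t/(1+t)^2$ lies between $\frac14\min(t,1/t)$ and $\min(t,1/t)$. Integrating the equation therefore gives
$$t|K(t)|\le4\int_{I_t}\min(s/t,t/s)\,s\big(|K(s)|^2+e(s)\big)\,ds .$$
Let $y(\tau)=\int_{I_\tau}t|K(t)|^2dt$. Minkowski's inequality in $L^2(I_\tau,dt/t)$ yields
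$$y(\tau)\le8\big(y(\tau)+\Delta\big)^2 .$$

We may assume that $\Delta<1/32$. Then $y$ takes no value in $(\Delta,1/32)$, because such a value would satisfy $y\le32y^2$. Since $y$ is continuous and $y(1)=0$, we get $y\le\Delta$ on both sides of $1$. By (7) with $A=(1+t)^{-1}I$,
$$\sum_ic_iR(f_i)=\int_0^\infty t\big(e+|K|^2\big)\,dt\le3\Delta .$$
Now apply Lemma 5. ∎

### 3.3. The remainder in Lehec's proof

Theorem 2 follows from Lemma 6 and the next lemma, applied to the normalized tuple.

**Lemma 7.** $\kappa\Delta\le2\delta$.

*Proof.* Fix $T$. Let $Z_i$ solve (4) for $f_i$, driven by $P_iB$ and started at $0$, and let $u_i$ be its drift. This is the Föllmer process (see [L2]). Its drift is Lipschitz in space on compact subintervals of $[0,T)$, so $Z_i$ is a function of $P_iB$. Its law has density $f_i(\omega_T)/f_{i,T}(0)$ with respect to Wiener measure, and
$$\log f_{i,T}(0)=\mathbb E\log f_i(Z_i(T))-\tfrac12\mathbb E\int_0^T|u_i|^2ds .$$

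The process $Z=\sum c_iZ_i$ equals $B+\int u\,ds$, where $u=\sum c_iu_i$. Apply the Boué–Dupuis formula [L1, Proposition 1] to $\log(h+\epsilon)$ and this drift. Using admissibility and letting $\epsilon\to0$, we get
$$\log (h*\gamma_T)(0)\ge\sum_ic_i\mathbb E\log f_i(Z_i(T))-\tfrac12\mathbb E\int_0^T|u|^2ds .$$
Hence
$$\delta_T:=\log(h*\gamma_T)(0)-\sum_ic_i\log f_{i,T}(0)\ge\frac12\int_0^T\mathbb E\Big[\sum_ic_i|u_i|^2-|u|^2\Big]ds .$$
Since $\sum c_i\dim E_i=n$, we have $\delta_T\to\delta$ as $T\to\infty$.

For $0<t<T$ put $\hat H_i=\nabla^2\log f_{i,t}(Z_i(T-t))$ and
$$q_T(t)=\sum_ic_i\mathbb E|\hat H_i|^2-\mathbb E\Big|\sum_ic_i\hat H_i\Big|^2 .$$
The integrand in the bound for $\delta_T$ is nonnegative at $s=0$, by (2). By (5) and Itô's isometry, its derivative is $q_T(T-s)$. Therefore
$$2\delta_T\ge\int_0^Tt\,q_T(t)\,dt .\tag{8}$$

Let $\hat M=-\Pi\sum c_i\mathbb E\hat H_i$. Replacing $\hat H_i$ by $\hat H_i+\hat MP_i$ does not change $q_T$. After this replacement, the weighted sum of the means is orthogonal to $\mathcal C$. Every chaos kernel of order $k\ge1$ has $k+2\ge3$ factors in $E_i$. So (3) applies in every chaos, and
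$$q_T(t)\ge\kappa\sum_ic_i\mathbb E|\hat H_i+\hat MP_i|^2 .$$

For fixed $t$, the density of $Z_i(T-t)$ is $f_{i,t}\gamma_{T-t}/f_{i,T}(0)$. As $T\to\infty$ it tends to $f_{i,t}$ pointwise, and hence in $L^1$. The Hessians are bounded, so the last sum tends to $e(t)$. Fatou's lemma in (8) finishes the proof. ∎

*Proof of Theorem 4.* Dilate $f$ as in Lemma 6 for the datum $n=m=c_1=1$, and dilate $h$ accordingly.

In (8) we now have $\hat H_i=\phi_iP_i$, where the scalar $\phi_i$ is one fixed functional of the Brownian motion $\langle v_i,B\rangle$. The chaos expansion gives $\operatorname{Cov}(\phi_i,\phi_j)\le|\langle v_i,v_j\rangle|\operatorname{Var}\phi_1$. Since $\sum c_i=n=\sum c_ic_j\langle v_i,v_j\rangle^2$,
$$q_T(t)=\sum_{i,j}c_ic_j\langle v_i,v_j\rangle^2\big(\mathbb E\phi_1^2-\mathbb E\phi_i\phi_j\big)\ge\Theta\operatorname{Var}\phi_1 .$$
Letting $T\to\infty$ as before gives $2\delta\ge\Theta\int_0^\infty t\operatorname{Var}(H_t)\,dt$. This integral is $\Delta$ for the one-dimensional datum. Apply Lemma 6 and use $d_H^2\le2$. ∎

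## 4. Proof of Theorem 1

In this section $c$ and $C$ depend only on the datum. Theorem 2 and (PL) control the marginals on $F_*$ and on each $F_S$. The main task is to show that these coordinates are independent, up to an error $C\sqrt\delta$.

### 4.1. Four lemmas

The first lemma is Barthe's transport argument [B] with an added weight. In Lemmas 8 and 9 we allow $E_i=\{0\}$, in which case integration over $E_i$ means evaluation at $0$.

**Lemma 8.** Consider a geometric datum. Suppose that $0<\int_{E_i}\varphi_i<\infty$, that $\Phi\ge0$, and that
$$\psi\Big(\sum_i c_iz_i\Big)\ge e^{\Phi(z_1,\dots,z_m)}\prod_i\varphi_i(z_i)^{c_i}\qquad\text{for all }z_i\in E_i.$$
Then there are random vectors $Z_i=\tau_i(P_iG)$, with densities $\varphi_i/\int\varphi_i$, such that
$$\int\psi\ge e^{\mathbb E\Phi(Z_1,\dots,Z_m)}\prod_i\Big(\int\varphi_i\Big)^{c_i}.$$

*Proof.* Normalize so that $\int\varphi_i=1$. Let $\tau_i=\nabla\chi_i$ be the Brenier map from $\gamma$ to $\varphi_i$. With Alexandrov Hessians, $\varphi_i(\tau_i)\det\nabla^2\chi_i=\gamma$ almost everywhere [M].

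The function $\chi=\sum c_i\chi_i\circ P_i$ is convex. The Brascamp–Lieb inequality for Gaussian functions gives
$$\det\nabla^2\chi\ge\prod_i(\det\nabla^2\chi_i\circ P_i)^{c_i}>0\quad\text{a.e.}$$
The change of variables formula for gradients of convex functions [M] now gives
$$\int\psi\ge\int\psi(\nabla\chi)\det\nabla^2\chi\ge\mathbb Ee^{\Phi(Z_1,\dots,Z_m)}.$$
Apply Jensen's inequality. ∎

We will apply this lemma to fibres. If one fibre has integral zero, the integrated inequality is trivial.

Taking $\Phi=0$ gives a useful consequence. Let $V$ be a subspace invariant under all $P_i$, and integrate over $V^\perp$. Then **the marginals of an admissible tuple are admissible for the datum $(E_i\cap V,c_i)$ on $V$, with the same $\delta$.**

**Lemma 9.** Suppose that $\bigcap_{i\in S}E_i=\{0\}$. For $i\in S$, let $\zeta_i$ be a Borel function of $P_iG$ with values in a separable pseudometric space. Then
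$$\inf_o\sum_{i\in S}\mathbb E\,d(\zeta_i,o)^2\le C\mathcal E,\qquad\mathcal E:=\sum_{i,j\in S}\mathbb E\,d(\zeta_i,\zeta_j)^2 ,$$
where $C$ depends only on the subspaces.

*Proof.* Write $S=\{1,\dots,k\}$. The operator $k^{-1}\sum_{i\in S}P_i$ has norm $\lambda<1$. Let $\phi_i$ be real square-integrable functions of $P_iG$. The argument for (2), with weights $1/k$ and applied in each Hermite degree, gives
$$\operatorname{Var}\Big(\frac1k\sum_i\phi_i\Big)\le\frac\lambda k\sum_i\operatorname{Var}\phi_i.$$
Consequently
$$\frac{1-\lambda}k\sum_i\operatorname{Var}\phi_i\le\frac1{2k^2}\sum_{i,j}\mathbb E(\phi_i-\phi_j)^2 .\tag{9}$$

Put $G^0=G$ and $G^r=P_rG^{r-1}+(I-P_r)G_r'$ for $1\le r\le k$, where the $G'_r$ are independent standard Gaussians. Each $G^r$ is standard Gaussian, and $\zeta_r(G^r)=\zeta_r(G^{r-1})$. By the triangle inequality,
$$\mathbb E\,d(\zeta_1(G^0),\zeta_1(G^k))^2\le C\mathcal E.$$

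The cross-covariance of $G^k$ and $G^0$ is $P_k\cdots P_1$, which has norm less than $1$. So their joint density is at least $c\,\gamma\otimes\gamma$ on the product of the unit balls. By averaging, some point $o=\zeta_1(x_0)$ satisfies
$$\mathbb E[d(\zeta_1,o)^2;|G|\le1]\le C\mathcal E.$$

Apply (9) to $\phi_i=\min(d(\zeta_i,o),R)$. This gives $\operatorname{Var}\phi_1\le C\mathcal E$. Together with the last bound, it yields $\mathbb E\phi_1^2\le C\mathcal E$. Let $R\to\infty$, and use the triangle inequality for the other indices. ∎

**Lemma 10.** For any admissible tuple and any model $g$,
$$\|h-g\|_1\le e^\delta-1+\sum_i\|f_i-g_i\|_1.$$

*Proof.* Take $x_i=P_ix$ in the definition of admissibility. Since $c_i\le1$, on $\{g>0\}$ we have
$$\frac hg\ge\prod_i\min(1,f_i/g_i)\circ P_i\ge1-\sum_i(1-f_i/g_i)_+\circ P_i .$$
Hence $\int(g-h)_+\le\frac12\sum\|f_i-g_i\|_1$. Finally, $\|h-g\|_1=e^\delta-1+2\int(g-h)_+$. ∎

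**Lemma 11.** Suppose that $m\ge2$ and that every $E_i$ is the whole space. If $(p_1,\dots,p_m;k)$ is admissible and the $p_i$ are bounded, then all $p_i$ are within $C(\log\int k)^{1/2}$ in $L^1$ of translates of one log-concave probability density.

*Proof.* We may assume that $\delta=\log\int k$ is small. The case $m=2$ is (PL), after normalizing the log-concave function.

For $m>2$, define the Lebesgue measurable function
$$k'(z)=\sup\Big\{\prod_{i<m}p_i(x_i)^{c_i'}:\ \sum_{i<m}c_i'x_i=z\Big\},\qquad c_i'=\frac{c_i}{1-c_m}.$$
The Prékopa–Leindler inequality gives $1\le\int k'\le e^{\delta/(1-c_m)}$. By induction and Lemma 10, the densities $p_1,\dots,p_{m-1}$ and $k'/\int k'$ are within $C\sqrt\delta$ of translates of one log-concave density. Now apply (PL) to $p_m$, $k'/\int k'$ and $k$. ∎

### 4.2. Approximate independence

We use two standard facts about log-concave densities in a fixed dimension (see [BGVV, CS]).

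- **(a)** If $\frac12I\preceq\operatorname{Cov}\ell\preceq3I$, then $\ell$ satisfies a Poincaré inequality with constant $C$, and $\|\ell(\cdot-a)-\ell\|_1\le C|a|$.
- **(b)** A log-concave density that is close enough in $L^1$ to a log-concave density with covariance $2I$ has covariance between $\frac32I$ and $3I$.

The threshold in (b) depends only on the dimension. Indeed, the isotropic log-concave densities form a compact subset of $L^1$, and $L^1$ convergence of log-concave densities implies convergence of moments.

Fix an independent subspace $F=F_S$. Since $c_S=1$, the identity $|v|^2=\sum c_i|P_iv|^2$ shows that
$$\bigcap_{i\in S}E_i=F.\tag{10}$$
The subspaces $E_i'=E_i\cap F^\perp$ form a geometric datum on $F^\perp$. By (10), Lemma 9 applies to $(E_i')_{i\in S}$.

For $i\in S$, write points of $E_i$ as $(x,y)\in F\times E_i'$, and let $p_i(x)$ and $q_i(y)$ be the marginals of $f_i$. For $i\notin S$, put $q_i=f_i$.

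**Proposition 12.** If $|S|\ge2$ and $\varepsilon>\sqrt\delta$, then $\|f_i-p_i\otimes q_i\|_1\le C\varepsilon$ for all $i\in S$.

*Proof.* We may assume that $\varepsilon$ is small. Apply Lemma 11 to the marginals on $F$. After translating the $f_i$ and applying a positive definite map on $F$, we have
$$\|p_i-p\|_1\le C\varepsilon\qquad(i\in S),\tag{11}$$
where $p$ is log-concave with covariance $I$.

For a given $i\in S$, let $(X,Y)\sim f_i$. Let $\nu_i(y)=f_i(\cdot,y)/q_i(y)$ be the conditional density of $X$ given $Y=y$. Conditional objects are given a fixed arbitrary value where $q_i=0$.

*Step 1: the fibres have nearly the same shape.* Let $d(\nu,\nu')=\inf_a\|\nu-\nu'(\cdot-a)\|_1$, and let $\mathcal L$ be the set of log-concave probability densities on $F$. Lemma 11, applied to the fibres, gives
$$\int_Fh\Big(x,\sum_ic_iy_i\Big)dx\ge e^{c\Phi(y)}\prod_iq_i(y_i)^{c_i},$$
where
$$\Phi(y)=\sum_{i,j\in S}d(\nu_i(y_i),\nu_j(y_j))^2+\sum_{i\in S}d(\nu_i(y_i),\mathcal L)^2 .$$

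Lemma 8 on $F^\perp$ provides a coupling with $c\,\mathbb E\Phi\le\delta$. By Lemma 9 there is a density $o$ with $\mathbb E\,d(\nu_i(Y),o)^2\le C\varepsilon^2$. The second sum in $\Phi$ then shows that $d(o,\mathcal L)\le C\varepsilon$. Hence there are $\ell\in\mathcal L$ and a Borel map $a$ such that
$$\mathbb E\|\nu_i(Y)-\ell(\cdot-a(Y))\|_1\le C\varepsilon .\tag{12}$$
For measurability, choose the values of $a$ in a countable dense set. It remains to show that $a(Y)$ is nearly constant.

*Step 2: noise removes little information about $Y$.* Let $X_t=X+B_t$, where $B$ is an independent Brownian motion in $F$ and $t\in[1,2]$. In this step, a subscript $t$ on a function means convolution with $\gamma_t$ in the $F$ variable only. Thus $f_{i,t}=f_i$ for $i\notin S$. For $i\in S$ put $u_i(\xi,y)=\nabla_\xi\log f_{i,t}(\xi,y)$.

For vectors $w_i\in F$, write $\bar w=\sum_{i\in S}c_iw_i$. Then
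$$\gamma_t(\bar w)=\exp\Big(\frac1{4t}\sum_{i,j\in S}c_ic_j|w_i-w_j|^2\Big)\prod_{i\in S}\gamma_t(w_i)^{c_i}.$$
Fix the $\xi_i$ and $y_i$, and apply Lemma 8 on $F$ to the functions $\varphi_i(w)=f_i(\xi_i+w,y_i)\gamma_t(w)$, $i\in S$. The barycentre of $\varphi_i$ is $tu_i(\xi_i,y_i)$. Jensen's inequality therefore gives
$$h_t\Big(\bar\xi,\sum_ic_iy_i\Big)\ge\exp\Big(c\sum_{i,j\in S}|u_i(\xi_i,y_i)-u_j(\xi_j,y_j)|^2\Big)\prod_{i\in S}f_{i,t}(\xi_i,y_i)^{c_i}\prod_{i\notin S}f_i(y_i)^{c_i}.$$

Next keep the $\xi_i$ fixed and apply Lemmas 8 and 9 on $F^\perp$. This gives
$$\int_{F^\perp}h_t(\bar\xi,y)\,dy\ge\exp\Big(c\sum_{i\in S}v_i(\xi_i)\Big)\prod_{i\in S}p_{i,t}(\xi_i)^{c_i},$$
where $v_i(\xi)$ is the trace of the covariance of $u_i(\xi,Y)$ given $X_t=\xi$.

A last application of Lemma 8, on $F$, gives $\mathbb Ev_i(X_t)\le C\delta$. The conditional mean of $u_i(\xi,Y)$ is $\nabla\log p_{i,t}(\xi)$, so this says that
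$$\mathbb E\,\mathcal I\big(\nu_i(Y)*\gamma_t\,\big|\,p_i*\gamma_t\big)\le C\delta .$$

By de Bruijn's identity, the left side is $-2\frac d{dt}\operatorname{MI}(X_t;Y)$. Here $\operatorname{MI}$ is mutual information, which is finite because $X$ is bounded. Let $\mu_t(\xi)$ be the conditional density of $Y$ given $X_t=\xi$. Since $Y,X_1,X_2$ is a Markov chain,
$$\mathbb E\,D\big(\mu_1(X_1)\|\mu_2(X_2)\big)=\operatorname{MI}(X_1;Y)-\operatorname{MI}(X_2;Y)\le C\delta .$$
Pinsker's inequality gives
$$\mathbb E\|\mu_1(X_1)-\mu_2(X_2)\|_1\le C\varepsilon .\tag{13}$$

*Step 3: $X_1$ is nearly independent of $Y$.* Let $U,U'$ be independent with density $p*\gamma$, and let $V=U+G$ with $G$ independent. We claim that all real Borel functions $\phi,\psi$ satisfy
$$\mathbb E|\phi(U)-\phi(U')|\le C\,\mathbb E|\phi(U)-\psi(V)| .\tag{14}$$
This is an $L^1$ form of a known maximal correlation bound (compare [KO]). We include the proof.

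For a Borel set $A$, put $r(v)=\mathbb P(U\in A|V=v)$. Then $\nabla r(v)=\operatorname{Cov}(1_A(U),U|V=v)$. The conditional law of $U$ is more log-concave than $\gamma$, so its covariance is at most $I$. Thus $|\nabla r(V)|^2\le\operatorname{Var}(1_A(U)|V)$. The Poincaré inequality (a) for $V$ gives
$$\operatorname{Var}1_A(U)=\mathbb E\operatorname{Var}(1_A(U)|V)+\operatorname{Var}r(V)\le C\,\mathbb E\operatorname{Var}(1_A(U)|V).$$

Let $U''$ be a conditionally independent copy of $U$ given $V$. The last inequality reads
$$\mathbb E|1_A(U)-1_A(U')|\le C\,\mathbb E|1_A(U)-1_A(U'')|.$$
Integrate it over the level sets of $\phi$. Since $\mathbb E|\phi(U)-\phi(U'')|\le2\mathbb E|\phi(U)-\psi(V)|$, this proves (14).

By (11), the laws of $(X_1,X_2)$ and $(U,V)$ differ by at most $C\varepsilon$ in total variation. The integrand in (13) is at most $2$, so (13) also holds for $(U,V)$. Apply (14) to $\phi=\mu_1(\cdot)(y)$ and $\psi=\mu_2(\cdot)(y)$, and integrate in $y$. We obtain
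$$\mathbb E\|\mu_1(U)-\mu_1(U')\|_1\le C\varepsilon.$$

By (11) again, we may replace $U,U'$ by independent copies of $X_1$. Jensen's inequality then gives $\mathbb E\|\mu_1(X_1)-q_i\|_1\le C\varepsilon$. The left side is the $L^1$ distance between the law of $(X_1,Y)$ and the product of its marginals. Conditioning on $Y$ instead, we get
$$\mathbb E\|\nu_i(Y)*\gamma-p_i*\gamma\|_1\le C\varepsilon .\tag{15}$$

*Step 4: removing the noise.* Put $\tilde\ell=\ell*\gamma$. By (11), (12) and (15),
$$\mathbb E\|\tilde\ell(\cdot-a(Y))-p*\gamma\|_1\le C\varepsilon.$$
Translating $\ell$ by a suitable value of $a$, and adjusting $a$ accordingly, we may assume that $\|\tilde\ell-p*\gamma\|_1\le C\varepsilon$. Then
$$\mathbb E\|\tilde\ell(\cdot-a(Y))-\tilde\ell\|_1\le C\varepsilon .\tag{16}$$
Moreover, (b) gives $\frac12I\preceq\operatorname{Cov}\ell\preceq2I$.

Fix $z\ne0$, and let $W$ be the centred coordinate in the direction of $z$ under $\tilde\ell$. Its variance is at most $3$, so $\mathbb P(|W|\le3)\ge2/3$. Testing against $W$ truncated to $[-4,4]$ gives
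$$\|\tilde\ell(\cdot-z)-\tilde\ell\|_1\ge\tfrac16\min(|z|,1).$$
By (a), it follows that $\|\ell(\cdot-z)-\ell\|_1\le C\|\tilde\ell(\cdot-z)-\tilde\ell\|_1$.

Now (12) and (16) give $\|f_i-\ell\otimes q_i\|_1\le C\varepsilon$. Taking marginals gives $\|p_i-\ell\|_1\le C\varepsilon$, and the proposition follows. ∎

### 4.3. Conclusion

We may assume that $\delta$ is small. Let $\varepsilon>\sqrt\delta$. We have
$$E_i=(E_i\cap F_*)\oplus\bigoplus_{S\ni i}F_S.$$
If $F_{\{i\}}\ne\{0\}$, then $E_i=F_{\{i\}}$ by (10), and there is only one summand. Otherwise apply Proposition 12 to each $S\ni i$. Taking marginals contracts $L^1$, so in either case $f_i$ is within $C\varepsilon$ of the product of its marginals on these summands.

We now choose the factors of the model.

- On $F_{\{i\}}$, take $g_{\{i\}}=f_i$.
- On $F_S$ with $|S|\ge2$, apply Lemma 11 to the marginals to obtain a log-concave $g_S$.
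- On $F_*$, discard the indices with $E_i\cap F_*=\{0\}$. The restricted datum has no independent subspace, so Theorem 2 provides $g_*$.

This gives a model $g$ and vectors $a_i$ with $\sum_i\|f_i-g_i(\cdot-a_i)\|_1\le C\varepsilon$. Remove the truncation as in Section 2. Lemma 10, applied after translation, gives the bound for $h$. Finally let $\varepsilon\downarrow\sqrt\delta$. ∎

## 5. Proof of Theorem 3

As in [A, AF], we use a spectral gap on Hermite modes near a Gaussian and then globalize by the heat flow. To keep the constants dimension-free, we split the perturbation into small and large values, in the spirit of [DEFFL].

In this section constants depend only on $\kappa$ and $c_1,\dots,c_m$. We use the Gaussian form of the Brascamp–Lieb inequality:
$$\mathbb E\prod_i\varphi_i(P_iG)^{d_i}\le\prod_i\big(\mathbb E\varphi_i(P_iG)\big)^{d_i}\qquad\text{if }d_i>0,\ \sum_id_iP_i\preceq I.\tag{17}$$
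To obtain it, complete the datum to a geometric one by adding lines that carry the function $1$.

Let $\varepsilon^2$ be the infimum in Theorem 3. We first assume that $\varepsilon$ is small.

### Orthogonality

The infimum is attained. Indeed, if the parameters of a sequence of Gaussian densities leave every compact set, their square roots tend weakly to $0$ in $L^2$. By symmetry we may assume that the minimizer is $b=0$, $\Gamma=I$.

Put $w_i=\sqrt{f_i/\gamma}\,(P_iG)-1$ and $|w|_c^2=\sum c_iw_i^2$. Then
$$\mathbb E|w|_c^2=\varepsilon^2,\qquad \mathbb E(2w_i+w_i^2)=0.$$
Stationarity in $b$ and in $\Gamma$ gives
$$\sum_ic_i\mathbb E[w_iP_iG]=0,\qquad\sum_ic_i\mathbb E\big[w_i(P_iG\otimes P_iG-P_i)\big]\perp\mathcal C .$$

On tuples of functions of the $P_iG$, consider the quadratic form
$$Q(w)=\sum_i c_i\operatorname{Var}w_i-\operatorname{Var}\Big(\sum_i c_iw_i\Big).$$
It is nonnegative by (2). The stationarity conditions and (3) give
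$$Q(w)\ge\kappa\sum_ic_i\operatorname{Var}w_i\ge\kappa\varepsilon^2-C\varepsilon^4 .\tag{18}$$

### Splitting

Fix $\theta\in(0,\frac12)$, and let $\eta_k=\theta2^{-k}$ for $1\le k\le\lceil1/\theta\rceil$. Every real $x$ satisfies $\sum_k\eta_k|x|1_{|x|>\eta_k}\le2x^2$. So we can choose $\eta=\eta_k$ such that the large parts $l_i=w_i1_{|w_i|>\eta}$ satisfy
$$\eta\sum_ic_i\mathbb E|l_i|\le2\theta\varepsilon^2 .\tag{19}$$

Put $s_i=w_i-l_i$ and define
$$U(w)=\prod_i(1+w_i)^{2c_i},\qquad\mathcal D(w)=1+\sum_ic_i(2w_i+w_i^2)-U(w).$$
Then $\mathbb E\mathcal D(w)=\delta_{\rm BL}$. Since $s_il_i=0$,
$$\mathcal D(w)=\mathcal D(s)+\mathcal D(l)-(U(s)-1)(U(l)-1).$$
Taylor's formula gives $|U(s)-1|\le C\eta$ and
$$\mathcal D(s)\ge2|s|_c^2-2\Big(\sum_i c_is_i\Big)^2-C\theta|s|_c^2.$$

Let $S=\{i:l_i\ne0\}$, a random set, and let $\alpha=\min\{1-c_{S'}:c_{S'}<1\}\in(0,1]$. There are two cases.

- If $c_S<1$, the arithmetic–geometric mean inequality gives $U(l)\le(1+\sum c_il_i)^2$. Hence $\mathcal D(l)\ge(1-c_S)|l|_c^2\ge\alpha|l|_c^2$. Also $U(l)\ge1-2\sum|l_i|$, so $|U(l)-1|\le C\sum c_i(|l_i|+l_i^2)$.
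- If $c_S\ge1$, we use only $l_i\ge-1$. This gives $\mathcal D(l)\ge|l|_c^2-C-U(l)$.

In both cases,
$$\begin{aligned}\mathcal D(w)\ge{}&2|s|_c^2-2\Big(\sum_i c_is_i\Big)^2+\alpha|l|_c^2-C\theta|w|_c^2\\&-C\eta\sum_ic_i|l_i|-C(1+U(l))1_{c_S\ge1}.\end{aligned}\tag{20}$$

### The last term is of higher order

Fix a set $S'$ with $c_{S'}\ge1$. Let $\lambda\le1$ be the largest eigenvalue of $\sum_{i\in S'}c_iP_i$, with unit eigenvector $v$. By Jensen's inequality,
$$1-\kappa\ge\langle\Lambda_3v^{\otimes3},v^{\otimes3}\rangle\ge\sum_{i\in S'}c_i|P_iv|^6\ge(\lambda/c_{S'})^3 .$$
Thus $c_{S'}/\lambda\ge1+\sigma$, where $\sigma=(1-\kappa)^{-1/3}-1>0$.

Put $\varphi_i=(1+|w_i|)^21_{|w_i|>\eta}$, so that $\mathbb E\varphi_i\le C_\theta\varepsilon^2$. Apply (17) with $d_i=c_i/\lambda$ for $i\in S'$. Provided $C_\theta\varepsilon^2\le1$, we get
$$\mathbb E\big[(1+U(l))1_{S=S'}\big]\le2\,\mathbb E\prod_{i\in S'}\varphi_i^{c_i/\lambda}\le2(C_\theta\varepsilon^2)^{1+\sigma}.$$

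### The local estimate

We have $|\mathbb Es_i|\le|\mathbb Ew_i|+\mathbb E|l_i|\le C_\theta\varepsilon^2$. Taking expectations in (20) and using (19), we obtain
$$\delta_{\rm BL}\ge2Q(s)+\alpha\,\mathbb E|l|_c^2-C\theta\varepsilon^2-C_\theta(\varepsilon^4+\varepsilon^{2+2\sigma}).$$
Since $Q(w)\le2Q(s)+2Q(l)$ and $Q(l)\le\mathbb E|l|_c^2$, the first two terms sum to at least $\frac\alpha2Q(w)$. Now use (18), and choose first $\theta$ and then $\varepsilon_0$ small. This gives
$$\delta_{\rm BL}\ge\tfrac14\alpha\kappa\,\varepsilon^2\qquad\text{whenever }\varepsilon\le\varepsilon_0 .$$

### The global estimate

Replace each $f_i$ by $f_i*\gamma_t$. By (17),
$$\Big(\prod_i f_i^{c_i}\circ P_i\Big)*\gamma_t\le\prod_i(f_i*\gamma_t)^{c_i}\circ P_i,$$
so $\delta_{\rm BL}(t)\le\delta_{\rm BL}(0)$.

The distance $\varepsilon(t)$ is continuous on $[0,\infty)$. It tends to $0$ as $t\to\infty$, because $\|f_i*\gamma_t-\gamma_t\|_1\to0$. If $\varepsilon(0)>\varepsilon_0$, there is therefore a time at which $\varepsilon(t)=\varepsilon_0$. The local estimate at that time gives $\delta_{\rm BL}(0)\ge\frac14\alpha\kappa\varepsilon_0^2$. Since $\varepsilon(0)^2\le2\sum c_i$, the theorem follows. ∎

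## 6. Sharpness

In these examples $h$ is the smallest admissible function. For $f_i=N(0,\sigma_i^2I)$, [L1, Lemma 4] gives
$$2\delta=\log\det\Big(\sum_ic_i\sigma_i^2P_i\Big)-\sum_ic_i\dim E_i\,\log\sigma_i^2 .$$

**The exponent.** If all $c_i=1$, the inequalities reduce to Fubini's theorem. Otherwise assume $c_1<1$. Take $\sigma_1^2=1+s$ and $\sigma_i=1$ for $i\ne1$. Then $\delta$ and $\delta_{\rm BL}$ are $O(s^2)$.

Since $c_1<1$, there is $j\ne1$ with $P_1P_j\ne0$. There are two cases.

- Suppose $E_1$ and $E_j$ share an independent subspace. The marginals of $f_1$ and $f_j$ on it are at distance at least $cs$ modulo translations, whereas those of a model coincide.
- Otherwise there are $x\in E_1\cap F_*$ and $y\in E_j\cap F_*$ with $\langle x,y\rangle\ne0$. A model at distance $o(s)$ would have a covariance with $\Gamma x=(1+s)x+o(s)$ and $\Gamma y=y+o(s)$. This contradicts the symmetry of $\Gamma$.

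So the distance is at least $cs$, and the exponents in Theorems 1–3 cannot be improved.

**The metric in Theorem 1.** Take $n=1$ and $c_1=c_2=\frac12$. Let $f_1$ and $f_2$ be uniform on $[0,1]$ and $[0,1+s]$. Then $\delta=O(s^2)$, while $d_H^2(f_1,f_2(\cdot-a))\ge2-2(1+s)^{-1/2}$ for every $a$. So Theorem 1 fails with $d_H$ in place of the $L^1$ distance.

**The factor $\kappa$.** In $\mathbb R^2$, take the four lines spanned by an orthonormal basis and by its rotation through a small angle $\vartheta$, all with weight $\frac12$. Then $\mathcal C=\mathbb RI$, and
$$\|\Lambda_2|_{\mathcal C^\perp}\|=\cos^2\vartheta,\qquad\|\Lambda_3\|=\tfrac12\Big(1+\sqrt{\cos^6\vartheta+\sin^6\vartheta}\Big).$$
Hence $\kappa\sim\frac34\vartheta^2$.

Put variance $1$ on the first vector of each basis and variance $2$ on the second. Then $\delta=\frac12\log(1+\frac18\sin^2\vartheta)$, while the infimum in Theorem 2 is a positive number independent of $\vartheta$. So the linear dependence on $\kappa$ is optimal.

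## References

- [A] B. Ammari, *Sharp quantitative stability of extremizable Brascamp–Lieb inequalities*, arXiv:2611.39551.
- [AF] B. Ammari, A. Figalli, *Quantitative stability without optimizers: sharp Gaussian approximation for Brascamp–Lieb inequalities*, arXiv:2612.02326.
- [B] F. Barthe, *On a reverse form of the Brascamp–Lieb inequality*, Invent. Math. 134 (1998).
- [BC] J. Bennett, M. Christ, *Remarks on Gaussian-stability for Brascamp–Lieb inequalities*, arXiv:2601.05551.
- [BCCT] J. Bennett, A. Carbery, M. Christ, T. Tao, *The Brascamp–Lieb inequalities: finiteness, structure and extremals*, Geom. Funct. Anal. 17 (2008).
- [BGVV] S. Brazitikos, A. Giannopoulos, P. Valettas, B.-H. Vritsiou, *Geometry of Isotropic Convex Bodies*, AMS, 2014.
- [BKX] K. J. Böröczky, P. Kalantzopoulos, D. Xi, *The case of equality in geometric instances of Barthe's reverse Brascamp–Lieb inequality*, arXiv:2203.01428.
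- [BL] H. J. Brascamp, E. H. Lieb, *Best constants in Young's inequality, its converse, and its generalization to more than three functions*, Adv. Math. 20 (1976).
- [CS] M. Cule, R. Samworth, *Theoretical properties of the log-concave maximum likelihood estimator of a multidimensional density*, Electron. J. Stat. 4 (2010).
- [DEFFL] J. Dolbeault, M. J. Esteban, A. Figalli, R. L. Frank, M. Loss, *Sharp stability for Sobolev and log-Sobolev inequalities, with optimal dimensional dependence*, Camb. J. Math. 13 (2025); arXiv:2209.08651.
- [ELS] R. Eldan, J. Lehec, Y. Shenfeld, *Stability of the logarithmic Sobolev inequality via the Föllmer process*, arXiv:1903.04522.
- [EM] R. Eldan, D. Mikulincer, *Stability of the Shannon–Stam inequality via the Föllmer process*, Probab. Theory Related Fields 177 (2020).
- [FHT] A. Figalli, P. van Hintum, M. Tiba, *Sharp quantitative stability for the Prékopa–Leindler and Borell–Brascamp–Lieb inequalities*, arXiv:2501.04656.
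- [KO] B. Klartag, O. Ordentlich, *The strong data processing inequality under the heat flow*, IEEE Trans. Inform. Theory (2025).
- [L1] J. Lehec, *Short probabilistic proof of the Brascamp–Lieb and Barthe theorems*, arXiv:1302.2066.
- [L2] J. Lehec, *Representation formula for the entropy and functional inequalities*, Ann. Inst. H. Poincaré Probab. Statist. 49 (2013).
- [Li] E. H. Lieb, *Gaussian kernels have only Gaussian maximizers*, Invent. Math. 102 (1990).
- [M] R. J. McCann, *A convexity principle for interacting gases*, Adv. Math. 128 (1997).
- [MR] J. M. Machado, J. P. G. Ramos, *A height transportation approach to the quantitative Prékopa–Leindler inequality*, arXiv:2611.03295.
- [V] S. I. Valdimarsson, *Optimisers for the Brascamp–Lieb inequality*, Israel J. Math. 168 (2008).
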